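# Complete delocalization of eigenfunctions on Weil–Petersson random hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sup-norm conjecture of Gilmore, Le Masson, Sahlsten and Thomas. On a Weil–Petersson random closed hyperbolic surface of genus $g$, all normalized eigenfunctions with eigenvalue in a compact subset of $(1/4,\infty)$ are bounded by $(\log g)^{C}/\sqrt g$. This follows from a pointwise local law for the resolvent down to the scale $(\log g)^C/g$. We also obtain Weyl's law on that scale and a polylogarithmic bound on multiplicities.

## 1. Introduction

Let $X=\Gamma\backslash\mathbb H$ be sampled from the moduli space $\mathcal M_g$ with the Weil–Petersson probability measure $\mathbb P$, and let $\Delta\ge0$ be its Laplacian. "With high probability" (w.h.p.) means with probability tending to $1$ as $g\to\infty$. Throughout, $\ell=\log g$.

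### Previous results

Gilmore, Le Masson, Sahlsten and Thomas [GLST] proved that w.h.p. an eigenfunction with eigenvalue $\lambda\ge1/4$ satisfies
$$\|\psi\|_\infty\lesssim_\lambda(\mathrm{InjRad}(X)\log g)^{-1/2}\|\psi\|_2 .$$
For $\lambda>1/4+\varepsilon$ they conjectured the bound $(\log g)^{\alpha(\varepsilon)}g^{-1/2}\|\psi\|_2$. The power $g^{-1/2}$ cannot be improved, since $X$ has area $4\pi(g-1)$.

To my knowledge, their logarithmic bound is the best one available in this model. For eigenvalues, Monk [Mo] proved Weyl's law in windows whose width is a negative power of $\log g$. For random covers of degree $n$, Kim and Tao [KT] recently obtained a saving $n^{-\alpha}$, with a small $\alpha>0$, both for sup norms and in Weyl's law. They plan to adapt their method to the Weil–Petersson model, and note that it does not give the optimal exponent.

Bounds of the conjectured strength are known for random regular graphs [BHY, HY] and random graph lifts [HX]. Those proofs use edge switchings and the recursive structure of trees.

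### New results

**Theorem 1.** *Let $I\subset(1/4,\infty)$ be a compact interval. W.h.p., every eigenfunction with eigenvalue in $I$ satisfies*
$$\|\psi\|_\infty\le\frac{(\log g)^{106}}{\sqrt g}\,\|\psi\|_2 .$$
*Moreover, there is a locally bounded function $C(\lambda)$ on $(1/4,\infty)$ such that w.h.p. this bound, multiplied by $C(\lambda)$, holds simultaneously for all eigenvalues $\lambda>1/4$.*

This proves the conjecture, with an absolute exponent and with the implied constant depending on $\lambda$, as in the theorem of [GLST]. The exponent $106$ is not optimized. We make no claim of uniformity as $\lambda\to1/4$ or $\lambda\to\infty$.

Write $z=E+i\eta=s(1-s)$ with $\eta>0$ and $\operatorname{Re}s>1/2$. Let $G(x,y)$ be the kernel of $(\Delta-z)^{-1}$ on $X$, and let $G_0(d(x,y))$ be the corresponding kernel on $\mathbb H$. Fix a smooth function $\chi_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
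$$L=\ell/400,\qquad m(t)=\chi_0(t-L)G_0(t),\qquad M(x,y)=\sum_{\gamma\in\Gamma}m(d(x,\gamma y)).$$

**Theorem 2 (local law).** *For every compact interval $I\subset(1/4,\infty)$ there are $c,\eta_0>0$ such that w.h.p., for all $E\in I$ and $\ell^{210}/g\le\eta\le\eta_0$,*
$$\sup_{x,y\in X}|G(x,y)-M(x,y)|\le\frac{\ell^{7}}{\sqrt{g\eta}}+g^{-c}.$$

**Corollary 3.** *W.h.p., every eigenvalue in $I$ has multiplicity at most $\ell^{211}$, and uniformly over intervals $J\subset I$ of length at least $\ell^{212}/g$,*
$$\#\{j:\lambda_j\in J\}=(1+o(1))\,(g-1)\int_J\tanh\big(\pi\sqrt{\lambda-1/4}\big)\,d\lambda .$$

### Method

We integrate by parts on moduli space, along deformations of the metric concentrated near a circle of radius $O(\log\log g)$. Such a deformation is trivial on $\mathbb H$. As a result, it acts almost linearly on $h=G-M$ when $h$ is small.

A first integration by parts shows that local averages of $|h(\cdot,x')|^2$ are almost subharmonic. The spectral gap compares them with the global average, which is controlled by $1/(g\eta)$. A second integration by parts converts this into a pointwise bound. Thus a small bound on $h$ improves itself, and we conclude by continuity in $\eta$.

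Three ideas come from random matrix theory: continuity in $\eta$ together with the Ward identity [ESY], high moment estimates by integration by parts [LS], and diffusion equations for $|G|^2$ [EKYY].

## 2. Geometry, and reduction to a self-improving estimate

Fix $I$, and let $z\in I+i(0,\eta_0]$. The small number $\eta_0=\eta_0(I)$ is chosen in Section 5; we also require $\operatorname{Re}s\le3/4$. We use the standard facts
$$G_0(t)=c(s)e^{-st}(1+O(e^{-2t}))\quad(t\ge1),\qquad G_0(t)=-\tfrac1{2\pi}\log t+O(1)\quad(t\le1),$$
where $|c(s)|\asymp1$, together with the corresponding derivative estimates and
$$\operatorname{Im}G_0(0)=\tfrac14\tanh(\pi\sqrt{E-1/4})+O(\eta).$$
Functions on $X$ are identified with their lifts to $\mathbb H$. For a kernel $F$ we write $F_a=F(a,\cdot)$, and similarly $m_a=m(d(a,\cdot))$. The operator $\Delta_i$ acts in the $i$-th variable.

### Good surfaces

Fix a small $\epsilon>0$. Let $\mathcal G\subset\mathcal M_g$ consist of the surfaces such that

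* the systole and $\lambda_1$ are at least $\epsilon$;
* for each $x\in\mathbb H$, the elements $\gamma\in\Gamma$ with $d(x,\gamma x)\le\ell/3$ lie in a cyclic group.

Mirzakhani [Mi, §4] proved that the systole is less than $\epsilon$ with probability $O(\epsilon^2)$, and that w.h.p. $\lambda_1$ exceeds an absolute positive constant. The second condition holds w.h.p. by Monk and Thomas [MT], who sharpened a result of [GLST]. Since $\epsilon$ is arbitrary, it suffices to prove our results on $\mathcal G$, outside an event of probability $o(1)$.

From now on constants may depend on $I$ and $\epsilon$, and $g$ is large. Every surface on which we make estimates will be $2$-bi-Lipschitz to a member of $\mathcal G$. Its systole and $\lambda_1$ are therefore bounded below, and the cyclic condition holds up to distance $40L$. Consequently
$$\#\{\gamma:d(a,\gamma b)\le t\}\le\begin{cases}Ce^t&\text{for all }t,\\ C(1+t)&\text{for }t\le20L.\end{cases}\tag{2.1}$$

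Given $o\in\mathbb H$, write $\rho=d(o,y)$, and let $[o,y]$ be the geodesic segment. Let $\operatorname{inj}(y)$ be the injectivity radius at $y$, and define
$$\mu(t)=\min(e^{-t/2},e^{3L-2t}),\qquad \omega(y)=e^{-\frac34\min(\operatorname{inj}(y),L)},$$
$$\Omega(y)=e^{-2\rho}+\omega(y)+\rho\sum_{\gamma\ne1}e^{-2d(\gamma y,[o,y])}.$$

**Lemma 4.** *For $1\le r\le L$ and $D_0\ge0$:*

(a) $\displaystyle\int_{\mathbb H}e^{-2d(y,w)}|\nabla m_b(w)|\,dw\le C\mu(d(y,b))$ *and* $\displaystyle\sum_{\gamma\ne1}\mu(d(y,\gamma y))\le C\omega(y)$;

(b) $\displaystyle\sum_{\gamma:\,d(o,\gamma b)\ge D_0}\int_{B(o,r)}\mu(d(y,\gamma b))\,dy\le Ce^{r/2}(e^{-D_0/4}+e^{-L})$;

(c) $\displaystyle\int_{B(o,r)}\Omega\le Cr^3e^{r/4}$.

*Proof.* For $t\ge1$ we have $|m'(t)|\le Ce^{-t/2}1_{t\le L+1}$. The triangle inequality gives the first part of (a), and (2.1) gives the second.

For (b), put $D=d(o,\gamma b)$. By the cosine rule,
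$$e^{-d(y,\gamma b)/2}\le C\big(e^{|\rho-D|}+\theta^2e^{\rho+D}\big)^{-1/2},$$
where $\theta\in[-\pi,\pi]$ is the angle at $o$. The average over $\theta$ is at most $C(1+D)e^{-(\rho+D)/2}$. Integrate in $\rho$ and sum over $D\le20L$ using (2.1). A term with $D>20L$ is at most $Ce^{6L-2D}$, and these terms sum to $O(e^{-L})$.

For (c), note that the part of $B(o,r)$ within distance $t$ of a geodesic $\mathcal A$ has area at most $C\min(re^t,e^r)$. Hence
$$\int_{B(o,r)}e^{-\frac34d(y,\mathcal A)}dy\le Cre^{r/4},\qquad\int_{B(o,r)}e^{-2d(y,\mathcal A)}dy\le Cr.\tag{2.2}$$
The elements $\gamma\neq1$ moving $o$ by at most $20L$, if there are any, have a common axis $\mathcal A$. They satisfy $d(y,\gamma y)\ge2d(y,\mathcal A)-C$. Thus $\omega\le e^{-3L/4}+Ce^{-\frac34d(\cdot,\mathcal A)}$ on $B(o,r)$, which bounds the integral of $\omega$.

Let $\pi$ be the projection to $\mathcal A$. The segment $[o,y]$ stays within bounded distance of $[o,\pi o]\cup\mathcal A\cup[\pi y,y]$. The distance formula in Fermi coordinates and the systole bound give $d(\gamma y,[\pi y,y])\ge d(y,\mathcal A)-C$. So for these $\gamma$,
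$$e^{-2d(\gamma y,[o,y])}\le Ce^{-2d(y,\mathcal A)}+Ce^{-2d(y,\gamma^{-1}[o,\pi o])}.$$
Apply (2.2) to each of the $O(r)$ elements with $d(o,\gamma o)\le10r$. The remaining elements contribute $O(1)$, by (2.1) and $d(\gamma y,[o,y])\ge d(o,\gamma o)-2r$. ∎

### The error kernel

Put $h=G-M$ and $\Lambda=\Lambda(X,z)=\sup|h|$. We have $(\Delta-z)M=1-\mathcal E$, where $\mathcal E$ is the periodization of a smooth radial kernel supported in $[L,L+1]$. By (2.1),
$$\|M_a\|_2\le C\ell,\qquad\|\mathcal E_a\|_2\le C\ell e^{-(\operatorname{Re}s-1/2)L},\qquad\|\mathcal E\|_{C^j}\le C_j\ell e^{-L/2}.\tag{2.3}$$
The kernel $h=G\mathcal E=\mathcal EG$ is smooth and symmetric, and $(\Delta_i-z)h=\mathcal E$. The Ward identity and Lemma 4(a) give
$$\eta\|G_x\|_2^2=\sum_j\frac{\eta|\psi_j(x)|^2}{(\lambda_j-E)^2+\eta^2}=\operatorname{Im}G(x,x)=\operatorname{Im}G_0(0)+O(\omega(x)+\Lambda).\tag{2.4}$$

Sections 3–6 prove the following.

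**Proposition 5.** *Uniformly for $z\in I+i(0,\eta_0]$ and $\delta$ satisfying*
$$\max\big(\ell^7(g\eta)^{-1/2},\,g^{-1/2000}\big)\le\delta\le\ell^{-95},$$
*we have $\mathbb P(X\in\mathcal G,\ \delta/2<\Lambda\le\delta)\le e^{-\ell^2}$.*

*Proof of Theorem 2.* Since $h=M\mathcal E+\mathcal EG\mathcal E$, (2.3) gives $\Lambda\le g^{-c}$ on $\mathcal G$ when $\eta=\eta_0$, for some $c=c(I)\in(0,1/2000]$. For $\eta\ge\ell^{210}/g$ we have $\|G_x\|_2\le C\ell/\eta\le g$. Therefore $|\partial_zh|=|G^2-\partial_zM|\le2g^2$, where $G^2$ is the operator square.

Apply Proposition 5 with $\delta=\ell^7(g\eta)^{-1/2}+g^{-c}$ at every point of a grid of mesh $g^{-4}$, and take a union bound. Start at $\eta_0$ and decrease $\eta$. At each grid point the bound $\Lambda\le\delta$ improves to $\Lambda\le\delta/2$. The Lipschitz estimate then gives $\Lambda\le\delta$ on the adjacent cells below, including the next grid point. ∎

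*Proof of Theorem 1.* Take $E=\lambda$ and $\eta=\ell^{210}/g$ in (2.4). This gives $|\psi(x)|^2\le C\eta\|\psi\|_2^2$, proving the first assertion.

Choose $n(g)\to\infty$ slowly enough that this assertion holds w.h.p. on $[\frac14+\frac1{n(g)},n(g)]$. A number $\lambda>1/4$ lies outside this interval only for $g\le g_0(\lambda)$, with $g_0$ locally bounded. For those eigenvalues use the local elliptic bound $\|\psi\|_\infty\le C(1+\lambda)\ell\|\psi\|_2$. It holds with an absolute constant when the systole is at least $1/\ell$, hence w.h.p. ∎

*Proof of Corollary 3.* Use Theorem 2 on a slightly larger interval $I'$. Averaging Lemma 4(c) over $o\in X$, with $r=L$, shows that $\omega$ has mean $O(L^3e^{-3L/4})$. Integrating (2.4) over $X$ gives
$$\frac1\pi\sum_j\frac{\eta}{(\lambda_j-E)^2+\eta^2}=(g-1)\Big(\tanh(\pi\sqrt{E-1/4})+O(\eta+\ell^{-1})\Big).$$
Taking $\eta=\eta_0$ gives $\sum_j(1+\lambda_j^2)^{-1}\le Cg$. Now take $\eta=\ell^{210}/g$. Every interval of length $\eta$ in $I'$ contains $O(g\eta)$ eigenvalues, which bounds multiplicities.

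Finally, integrate over $E\in J$. The weight given to $\lambda_j$ differs from $1_J(\lambda_j)$ by at most $C\eta/(\eta+d(\lambda_j,\partial J))$ inside $I'$, and by at most $C\eta/(1+\lambda_j^2)$ outside $I'$. These errors sum to $O(g\eta\ell)=o(g|J|)$. ∎

### Cutoffs

Fix $z,\delta$ as in Proposition 5, and put
$$u=h/\delta .$$
Let $\operatorname{dist}$ be the logarithm of the optimal bi-Lipschitz constant between two surfaces. Define
$$\Phi(X)=\max\big(\Lambda/\delta,\ 1+3\operatorname{dist}(X,\mathcal G)\big),\qquad\mathcal U_n=\{\Phi\le n\},\qquad\phi_n=\min(1,(n+1-\Phi)_+).$$
By Mumford's compactness theorem, $\phi_1$ and $\phi_2$ are compactly supported Lipschitz functions on $\mathcal M_g$. All estimates below are made on $\mathcal U_3$. There, (2.3) and interior elliptic estimates on $\mathbb H\times\mathbb H$ give
$$\|u\|_{C^j}\le C_j,\qquad\|(\Delta_i-z)u\|_{C^j}\le C_j\delta.\tag{2.5}$$

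## 3. Varying the metric

We use the Riemannian description of Teichmüller space [T, Y]. Its tangent vectors are the traceless, divergence-free symmetric $2$-tensors $k$, called *TT tensors*. These are the real parts of holomorphic quadratic differentials. In particular, $\nabla k$ is totally symmetric, and $\|k\|_\infty\le C\|k\|_2$ on our surfaces. The Weil–Petersson metric is, up to a constant, the $L^2$ metric.

Every path in Teichmüller space lifts to a *horizontal* path of hyperbolic metrics $\mathsf g_t$, meaning one with TT velocity. The area form is constant along such a path. We write $D_k$ for differentiation in the direction $k$ with all marked points held fixed, and extend it complex linearly in $k$. Then
$$D_k\Delta=\operatorname{div}(k\nabla\,\cdot\,),\qquad D_kd(a,b)=\tfrac12\int_{[a,b]}k,$$
where $k$ is evaluated on the unit tangent to the segment.

Let $e$ be a unit vector at $y\in\mathbb H$. Choose a disc coordinate $w$ centred at $y$, with $e$ along the real axis, and put
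$$q=q_{y,e}=\operatorname{Re}(4\,dw^2).$$
Then $|q|\le Ce^{-2d(y,\cdot)}$. On the real axis, at distance $t$ from $y$, the value of $q$ on the unit tangent is $\operatorname{sech}^4(t/2)$. We record
$$\int_0^\infty\operatorname{sech}^4(t/2)\,dt=\tfrac43,\qquad\int_0^\infty e^{-t}\operatorname{sech}^4(t/2)\,dt=\tfrac23.\tag{3.1}$$

The mean value property gives $\int_{\mathbb H}\langle k,q\rangle=\frac{8\pi}3k(e,e)$ for bounded TT tensors. So, for an orthonormal basis $(k_j)$ of the TT tensors on $X$,
$$k_{y,e}:=\tfrac32\sum_{\gamma\in\Gamma}\gamma^*q_{y,e}=4\pi\sum_jk_j(e,e)\,k_j,\qquad\|k_{y,e}\|_1\le C.\tag{3.2}$$

For a function $f$, define $Hf(y)=\nabla^2f(e,e)+\frac z2f(y)$.

**Lemma 6.** (a) *For $a\ne b$,*
$$\int_{\mathbb H}q(\nabla G_{0,a},\nabla G_{0,b})=\tfrac12G_0'(d(a,b))\int_{[a,b]}q .$$

(b) *If $\|f\|_{C^1}\le C$ and $\|(\Delta-z)f\|_{C^2}\le C\delta$ on $\mathbb H$, then*
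$$\tfrac32\int_{\mathbb H}q(\nabla m_y,\nabla f)=-\frac2{1+s}Hf(y)+O(\delta).$$

(c) *There is a smooth $\kappa_z$, supported in $[1,2]$ and with bounded $C^1$ norm, such that for all such $f$,*
$$Hf(y)=\int_{\mathbb H}\kappa_z(t)\cos(2\vartheta)\,f+O(\delta).$$
*Here $(t,\vartheta)$ are polar coordinates at $(y,e)$.*

*Proof.* (a) Consider the real vector field
$$\xi=\Big(\tfrac12\bar w-\tfrac12w\bar w^2+\tfrac16w^2\bar w^3-\tfrac16w^3\Big)\partial_w+\text{complex conjugate}.$$
Direct differentiation gives $\operatorname{div}\xi=0$ and $\mathcal L_\xi\mathsf g=q$. Hence
$$\operatorname{div}(q\nabla\,\cdot\,)=[\xi,\Delta],\qquad(\xi_a+\xi_b)d(a,b)=\tfrac12\int_{[a,b]}q .$$
The assertion is then the kernel form of $-G_0[\xi,\Delta]G_0=[\xi,G_0]$. Since $\xi$ and its derivatives grow at most like $e^t$, the integrations by parts have no boundary terms at infinity when $\operatorname{Re}s$ is large. Both sides of (a) continue analytically to $\operatorname{Re}s>0$.

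(b), (c) Both integrals depend only on the Fourier coefficient $v(t)=\frac1\pi\int f\cos2\vartheta\,d\vartheta$. It satisfies
$$v''+\coth t\,v'-\frac{4v}{\sinh^2t}+zv=O(\delta\min(t^2,1)),\qquad v''(0)=Hf(y)+O(\delta).$$
Let $v_0\sim t^2/2$ be the regular homogeneous solution. All homogeneous solutions decay exponentially at infinity, because $1/2\le\operatorname{Re}s\le3/4$. Variation of constants gives
$$v=Hf(y)\,v_0+O(\delta)\quad\text{in }C^1([0,\infty)).$$
For (c), take $\kappa_z$ to be a suitably normalized bump function times $\overline{v_0}$.

For (b), replacing $m$ by $G_0$ costs $O(e^{-L})=O(\delta)$, and we obtain
$$\int q(\nabla G_{0,y},\nabla f)=C(s)Hf(y)+O(\delta),$$
with no error for exact solutions. To find $C(s)$, take $a=y$ in (a), divide by $G_0(d(y,b))$, and send $b$ to infinity along the real axis. The function $G_{0,b}/G_0(d(y,b))$ tends to a plane wave $f$ with
$$Hf(y)=s^2+z/2=s(1+s)/2.$$
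Dominated convergence applies outside $B(b,1)$, and that ball contributes $O(e^{-2d(y,b)})$. The right side of (a) tends to $-2s/3$ by (3.1). Hence $C(s)=-4/(3(1+s))$. ∎

**Lemma 7.** *For every TT tensor $k$ on $X$,*
$$D_ku(a,b)=\int_Xk(\nabla M_a,\nabla u_b)+\int_Xk(\nabla u_a,\nabla M_b)+O(\delta\|k\|_1).\tag{3.3}$$
*Consequently, for $n=1,2$ and almost every $X\in\mathcal U_3$,*
$$\sup|D_ku|+|D_k\phi_n|\le C\ell\|k\|_2+C\delta\|k\|_1.\tag{3.4}$$

*Proof.* By continuity we may assume that $a\ne b$ in $X$. The resolvent identity gives $D_kG(a,b)=\int_Xk(\nabla G_a,\nabla G_b)$. Substitute $G=M+\delta u$. Since $L^2e^{-L/2}\le\delta^2$, it suffices to prove
$$\Big|D_kM(a,b)-\int_Xk(\nabla M_a,\nabla M_b)\Big|\le CL^2e^{-L/2}\|k\|_1.\tag{3.5}$$

Let $e'$ be $e$ rotated by $\pi/4$. By (3.2),
$$k=\frac1{2\pi}\int_X\big(k(e,e)k_{y,e}+k(e',e')k_{y,e'}\big)\,dy.$$
So we need only bound the left side of (3.5) by $CL^2e^{-L/2}$ when $k=\sum_\gamma\gamma^*q_{y,e}$. After unfolding, the difference is $\sum_{\gamma,\gamma'}\mathcal R(\gamma a,\gamma'b)$, where
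$$\mathcal R(a,b)=\tfrac12m'(d(a,b))\int_{[a,b]}q-\int_{\mathbb H}q(\nabla m_a,\nabla m_b).$$
Subtracting Lemma 6(a), and using $|(G_0-m)'|\le Ce^{-L/2}$, gives $|\mathcal R|\le Ce^{-L/2}$.

Also, $\mathcal R=0$ when $d(a,b)>2L+2$, and directly from its definition,
$$|\mathcal R(a,b)|\le CL\sup_{B(a,L+1)}|q|\le Ce^{3L-2d(y,a)}.$$
There is no logarithmic divergence here as $b\to a$. Indeed, on $2d(a,b)\le d(a,w)\le1$ we may replace $\nabla m_b$ by $\nabla m_a$, with pointwise error $O(d(a,b)/d(a,w)^2)$. The function $q(\nabla m_a,\nabla m_a)$ has mean zero on circles about $a$. The remaining small disc contributes $O(\sup_{B(a,1)}|q|)$.

Use the first bound on the $O(L^2)$ nonzero terms with $d(y,\gamma a)\le20L$, and the second bound on the others. By (2.1), this proves (3.5).

Finally, $\int_X|k||\nabla M_a|\le C\|k\|_\infty+C\ell\|k\|_2$, and $|D_k\operatorname{dist}(X,\mathcal G)|\le C\|k\|_\infty$. These bounds give (3.4). ∎

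Take $k=k_{y,e}$ and $a=y$ in (3.3). Unfold $M$ in the first integral, and apply Lemmas 6(b) and 4(a). We obtain
$$(D_{k_{y,e}}u)(y,b)=-\frac2{1+s}Hu_b(y)+\mathcal K(y,b)+O(\omega(y)+\delta),\tag{3.6}$$
where the *cross term* is
$$\mathcal K(y,b)=\tfrac32\sum_\gamma\int_{\mathbb H}q_{y,e}(\nabla u_y,\nabla m_{\gamma b}).$$
Its $\gamma$-th summand is $O(\mu(d(y,\gamma b)))$. On the diagonal the two integrals in (3.3) are equal, so
$$(D_{k_{y,e}}u)(y,y)=-\frac4{1+s}Hu_y(y)+O(\omega(y)+\delta).\tag{3.7}$$

## 4. Integration by parts on moduli space

Let $\mathbb E$ denote expectation over $X$ and two independent uniform points $o,x'\in X$. The norms $\|\cdot\|_{L^{2p}}$ refer to this probability space. Functions of the metric and of marked points are always assumed invariant under diffeomorphisms.

Lift $o$ to $\mathbb H$. From now on $e=\nabla\rho$ is the radial unit vector, and $k_y=k_{y,e}$. Let $\beta$ be smooth and supported in $[1,L]$, and let $f(y)=f(X,x',y)$ be smooth. Define
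$$V=\int_{\mathbb H}\beta(\rho)f(y)\,k_y\,dy .$$
This is $4\pi$ times the orthogonal projection onto TT tensors of the periodization of $\beta f\,d\rho^2$. By (2.1) and (3.2),
$$\|V\|_2^2\le C\ell\int_{\mathbb H}|\beta f|^2,\qquad\|V\|_1\le C\int_{\mathbb H}|\beta f|.\tag{4.1}$$

**Lemma 8.** *There is a function $\mathcal D(X,o,x')$ such that*
$$\mathbb E[\Psi\mathcal D]=-\mathbb E[D_V\Psi]\tag{4.2}$$
*whenever $\Psi$ is a smooth function of $(X,o,x')$ times a compactly supported Lipschitz function of $X$. On $\mathcal U_3$,*
$$\mathcal D=\int_{\mathbb H}\Big(\beta\,(D_{k_y}f)(y)+(\beta'+\beta)f(y)\Big)dy+O\Big(\|f\|_\infty\int_{\mathbb H}(|\beta|+|\beta'|)\,\Omega\Big).\tag{4.3}$$

*Proof.* The one-form dual to $V$ is $\sigma(k)=4\pi\int_{\mathbb H}\beta f\,k(e,e)$. Apply the divergence theorem on the orbifold $\mathcal M_g$ to the one-form $\int_{X^2}\Psi\sigma\,do\,dx'$. Since horizontal paths preserve area, we get (4.2) with
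$$\mathcal D=\sum_j\frac d{dt}\Big|_{t=0}\sigma_{\mathsf g^j_t}(\dot{\mathsf g}^j_t).$$
Here $\mathsf g^j_t$ is the horizontal lift of the Weil–Petersson geodesic with initial velocity $k_j$. We compute one summand, writing $k=k_j$.

*The acceleration* (compare [Y, §3.6]). Differentiating the two TT conditions gives
$$\operatorname{tr}\ddot{\mathsf g}=|k|^2,\qquad\operatorname{div}\ddot{\mathsf g}=\tfrac34\,d|k|^2 .$$
The geodesic equation says that $\ddot{\mathsf g}$ is orthogonal to TT tensors. This is because the connection term of the $L^2$ metric, evaluated on a traceless $k$ in dimension two, is a multiple of $\mathsf g$. The traceless Hessian satisfies $\operatorname{div}\mathring\nabla^2=-\frac12d(\Delta+2)$. These facts determine
$$\ddot{\mathsf g}=\tfrac12|k|^2\mathsf g+N_k,\qquad N_k=-\tfrac12\mathring\nabla^2(\Delta+2)^{-1}|k|^2 .$$

*The radial vector.* Let $e^\perp$ be the angular unit vector. We have $\dot\rho=\frac12\int_0^\rho k(e,e)\,dt$ and $\dot e=\nabla\dot\rho-ke$. In polar coordinates $(t,\theta)$ about $o$, the symmetry of $\nabla k$ gives
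$$\partial_\theta[k(e,e)]=\sinh t\,\partial_t[k(e,e^\perp)]+2\cosh t\,k(e,e^\perp).$$
Integrating by parts in $t$, we find
$$\nabla\dot\rho=\tfrac12ke+\tfrac12Z_ke^\perp,\qquad Z_k=\int_0^\rho\frac{\cosh t}{\sinh\rho}\,k(e,e^\perp)\,dt .$$
Since $|ke|^2=\frac12|k|^2$, the derivative of $\dot{\mathsf g}_t(e,e)$ is $N_k(e,e)+k(e,e^\perp)Z_k$. Therefore
$$\mathcal D=4\pi\sum_j\int_{\mathbb H}\Big(\beta\,k_j(e,e)D_{k_j}f+\beta'f\,k_j(e,e)D_{k_j}\rho+\beta f\,k_j(e,e^\perp)Z_{k_j}+\beta f\,N_{k_j}(e,e)\Big).$$

*Summing over $j$.* The first term gives $\beta D_{k_y}f$. In the second and third terms, use (3.2) for $e$ and for its rotation $e'$, noting that $k(e',e')=k(e,e^\perp)$. The terms $\gamma=1$ give the following coefficients of $\beta'f$ and $\beta f$:
$$\tfrac34\int_0^\rho\operatorname{sech}^4(t/2)\,dt,\qquad\tfrac32\int_0^\rho\frac{\cosh(\rho-t)}{\sinh\rho}\operatorname{sech}^4(t/2)\,dt .$$
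Both are $1+O(e^{-2\rho})$ by (3.1). The terms $\gamma\ne1$ change these coefficients by $O(\Omega)$.

For the last term, (3.2) gives $\sum_j|k_j|^2=\frac3{2\pi}+B$, where $|\nabla^nB|\le C_n\omega$. The constant is annihilated by $\mathring\nabla^2(\Delta+2)^{-1}$. The kernel of $(\Delta+2)^{-1}$ on $\mathbb H$ decays like $e^{-2t}$, and $\omega(w)\le e^{\frac34d(w,y)}\omega(y)$. Thus $|(\Delta+2)^{-1}B|\le C\omega$. Interior elliptic estimates now give $|\sum_jN_{k_j}|\le C\omega$. ∎

**Lemma 9.** *Let $S(X,o,x')$ be smooth, let $\phi\in\{\phi_1,\phi_2\}$, and let $p\ge1$ be an integer. Put*
$$\Theta=|D_V\phi|+|D_VS|+|D_V\bar S|,\qquad\Xi=1_{\phi>0}\big(|\mathcal D-S|+2p\Theta+\sqrt{p\Theta}\big).$$
*Then $\|\phi S\|_{L^{2p}}\le2\|\Xi\|_{L^{2p}}$.*

*Proof.* Taking $\Psi=\phi^{2p}S^{p-1}\bar S^p$ in (4.2) gives
$$\mathbb E|\phi S|^{2p}\le\mathbb E\big[|\phi S|^{2p-1}\Xi+|\phi S|^{2p-2}\Xi^2\big].$$
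Apply Hölder's inequality and solve the resulting quadratic inequality. ∎

## 5. Local averages

Put $R=60\log\ell$. Fix a smooth $\chi\ge0$, supported in $[0,1]$ and of integral $1$. Take its support close enough to $0$ that
$$\Big|\int e^{(2s-1)t}\chi(t)\,dt\Big|\ge\tfrac12\tag{5.1}$$
for all $z$ under consideration. For a function $T$ of the radius, write $\widetilde T(r)=\int\chi(t)T(r+t)\,dt$.

**Proposition 10.** *There is a set $\mathcal B\subset\mathcal M_g$ with $\mathbb P(\mathcal B)\le e^{-\ell^3}$ such that the following hold for $X\in\mathcal U_2\setminus\mathcal B$ and all $o,x'$.*

(A) *If $T(\rho)$ is the mean of $u(y,y)$ on the circle of radius $\rho$ about $o$, then $|\widetilde T'|\le C\ell^{-12}$ on $[2R,4R]$.*

(B) $\displaystyle e^{-3R}\int_{B(o,3R+1)}|u_{x'}|^2\le C\ell^{-11}$.

*Proof.* We treat both parts together, using the following kernels and parameters:

* in case (A), $F(y,y')=u(y,y')$ and $s_1=s_2=s$;
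* in case (B), $F(y,y')=u_{x'}(y)\overline{u_{x'}(y')}$, $s_1=s$ and $s_2=\bar s$.

Put $z_i=s_i(1-s_i)$, $\alpha_i=1/(1+s_i)$ and $f(y)=F(y,y)$. Let $\partial_i$ and $\partial_i^\perp$ be the unit radial and angular derivatives in the $i$-th variable. Let $\langle\cdot\rangle$ denote restriction to the diagonal, followed by the mean over the circle of radius $\rho$. Define
$$T=\langle F\rangle,\qquad Y_i=\langle\partial_iF\rangle,\qquad H_i=\langle(\partial_i^2+z_i/2)F\rangle,$$
$$Q=\langle\partial_1^\perp\partial_2^\perp F\rangle,\qquad W=\langle\partial_1\partial_2F\rangle-Q .$$

*Step 1: a relation forced by the Weil–Petersson measure.* For $r\in[R,4R]$, take $\beta(\rho)=\chi(\rho-r)/(2\pi\sinh\rho)$. Insert (3.7), respectively (3.6), in (4.3). By Lemma 4, the terms involving $\mathcal K$ and $\Omega$ contribute $O(e^{-r/2})$. Integrating the term $(\beta'+\beta)f$ by parts gives
$$\mathcal D=-\big(\widetilde T'+2\alpha_1\widetilde H_1+2\alpha_2\widetilde H_2\big)(r)+O(\ell^{-30}).$$

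Let $S$ be the main term on the right, with each operator $\partial_i^2+z_i/2$ replaced by the integral in Lemma 6(c) or its complex conjugate. Then $|\mathcal D-S|\le C\ell^{-30}$.

The quantity $S$ is a sum of integrals of $F(y,y)$, $F(w,y)$ and $F(y,w)$, over $\rho\in[r,r+1]$ and $d(y,w)\in[1,2]$. By the cosine rule, the weights are functions of the three distances between $o,y,w$, with $C^1$ norm $O(e^{-r})$. Hence
$$|D_kS|\le C\sup|D_ku|+Cr\|k\|_\infty,$$
and $S$ is $C$-Lipschitz in $(o,x',r)$.

By (4.1), $\|V\|_2\le C\ell^{1/2-30}$ and $\|V\|_1\le C$. Thus (3.4) gives $\Theta\le C\ell^{-28}$. Lemma 9, with $\phi=\phi_2$ and $p=\lceil\ell^3\rceil$, yields
$$\|\phi_2S\|_{L^{2p}}\le C\ell^{-25/2}.$$
If $|S|>\ell^{-12}$ at some $(o,x',r)$, then $|S|>\ell^{-12}/2$ on a set of normalized measure at least $g^{-3}$. Markov's inequality therefore shows that, outside a set $\mathcal B$ of probability at most $e^{-\ell^3}$, every $X\in\mathcal U_2$ satisfies
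$$\widetilde T'+2\alpha_1\widetilde H_1+2\alpha_2\widetilde H_2=O(\ell^{-12})\quad\text{on }[R,4R],\tag{5.2}$$
for all $o,x'$ and in both cases.

*Step 2: a closed system of differential equations.* By (2.5),
$$\partial_i^2F=-\coth\rho\,\partial_iF-(\partial_i^\perp)^2F-z_iF+O(\delta),$$
and this equation may be differentiated. Integration by parts in the angle gives, up to errors $O(\delta+e^{-2\rho})$,
$$T'=Y_1+Y_2,\qquad H_i=Q-Y_i-\tfrac{z_i}2T,$$
$$Y_i'=2H_i+Y_i+W,\qquad W'=-2W-z_1Y_2-z_2Y_1 .$$
For the last identity, the angular terms in $\langle\partial_1\partial_2F\rangle'$ sum to $Q'+2\coth\rho\,Q$.

Put $Y=Y_1+Y_2$, $J=Y_1-Y_2$, $\alpha=\alpha_1+\alpha_2$ and $\zeta=z_1-z_2$. Average the identities against $\chi$. We can eliminate $H_1$ and $H_2$ using (5.2) and the relation $H_1-H_2=-J-\zeta T/2$. Dropping tildes, we obtain on $[R,4R]$, with errors $O(\ell^{-12})$,
$$\begin{aligned}
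T'&=Y,& Y'&=\Big(1-\frac2\alpha\Big)Y+2W+\frac{\alpha_1-\alpha_2}{\alpha}(2J+\zeta T),\\
J'&=-J-\zeta T,\qquad& W'&=-2W-\frac{z_1+z_2}2Y+\frac\zeta2J .
\end{aligned}\tag{5.3}$$
All four functions are bounded.

*Step 3: case (A).* Here $(Y,W)$ satisfies a closed system with matrix
$$\begin{pmatrix}-s&2\\-z&-2\end{pmatrix}.$$
Its eigenvalues are $-2s$ and $s-2$, both with real part at most $-1$. Hence $Y=O(\ell^{-12}+e^{-R/2})$ on $[2R,4R]$. This proves (A).

*Step 4: case (B).* Now (5.3) is a real system in $(T,Y,W,iJ)$. At $\eta=0$ we have
$$\alpha=\frac3{2+E},\qquad\frac{\alpha_1-\alpha_2}\alpha=\frac{2i}3\sqrt{E-1/4}.$$
The eigenvalues are then $0$, $-1$, and the roots $\nu$ of
$$3(\nu+1)^2+(1+2E)(\nu+1)+8E-2=0 .$$
These roots have real part less than $-1$, because $E>1/4$. For small $\eta$ there are therefore three eigenvalues with real part at most $-3/4$, and one simple real eigenvalue $\nu_0=O(\eta)$.

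Normalize the eigenvector for $\nu_0$ by $T=1$. Then
$$Y=\nu_0,\qquad J=-2i\eta+O(\eta^2),\qquad W=-E\nu_0/2+O(\eta^2).$$
The equation for $Y'$ gives
$$\nu_0=\frac{4\sqrt{E-1/4}}{1+5E}\,\eta+O(\eta^2).$$
Choose $\eta_0(I)$ so that these statements hold, with $\nu_0\ge0$, for $\eta\le\eta_0$. On $[2R,4R]$ the solution is within $O(\ell^{-12})$ of a multiple of this eigenvector. Since $\widetilde T\ge0$, we conclude that
$$\widetilde T'=\nu_0\widetilde T+O(\ell^{-12})\ge-C\ell^{-12}.$$

Set $r=3R+1$, and define a bounded function on $X$ by
$$A(o)=\int\frac{\chi(\rho-r)}{2\pi\sinh\rho}\Big(\int_{B(o,\rho)}|u_{x'}|^2\Big)d\rho .$$
Radial convolution commutes with $\Delta$, so Green's formula gives $\Delta A=-\widetilde T'(r)\le C\ell^{-12}$. Let $\bar A$ be the mean of $A$. Positivity of the heat kernel gives, for $t\ge1$,
$$A\le e^{-t\Delta}A+Ct\ell^{-12}\le\bar A+C\sqrt g\,e^{-\lambda_1(t-1)}+Ct\ell^{-12}.$$
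By (2.3) and (2.4),
$$\bar A\le\frac{C\|h_{x'}\|_2^2}{\delta^2g}\le\frac{C\ell^2}{\delta^2g\eta}\le C\ell^{-12}.$$
Taking $t$ to be a large constant times $\ell$ gives $A\le C\ell^{-11}$. This proves (B). ∎

## 6. The pointwise estimate

In this section we take
$$r=3R,\qquad\beta(\rho)=G_0(\rho)\,e^{(2s-1)(\rho-r)}\chi'(\rho-r).$$
Thus $|\beta|+|\beta'|\le Ce^{-r/2}$, and $e^{r/2}=\ell^{90}$. The oscillating factor is chosen to cancel the cross term.

**Lemma 11.** *Uniformly in $z,\delta,o,x'$, the integral $\int_{\mathbb H}\beta\,\mathcal K(y,x')\,dy$ is $O(1)$ on $\mathcal U_2$, and is $o(1)$ on $\mathcal U_2\setminus\mathcal B$.*

*Proof.* Lemma 4(b) gives the first assertion. It also shows that the lifts of $x'$ at distance at least $D_0$ from $o$ contribute $O(e^{-D_0/4}+e^{-L})$. Only $O(1+D_0)$ lifts remain. It therefore suffices to prove
$$\int_{\mathbb H}\beta(\rho)\Big(\int_{\mathbb H}q_{y,e}(\nabla u_y,\nabla m_b)\Big)dy\longrightarrow0\tag{6.1}$$
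along any sequence with $g\to\infty$, $X\in\mathcal U_2\setminus\mathcal B$ and $d(o,b)$ bounded. Place $o$ at the centre of the disc. Passing to a subsequence, assume that $b$ and $z$ converge.

*Step 1: passage to a limit.* Let $\iota_\theta$ be the orientation-preserving isometry from the upper half-plane that sends $ie^{-t}$ to the point with polar coordinates $(r+t,\theta)$. Put
$$u^{\theta,t}(w,w')=u\big(\iota_\theta(e^{-t}w),\iota_\theta(e^{-t}w')\big).$$
By (2.5), along a further subsequence all the limits
$$U_j=\lim\iint e^{-ij\theta}\chi'(t)\,u^{\theta,t}\,dt\,d\theta\qquad(j\in\mathbb Z)$$
exist locally smoothly. Each $U_j$ is symmetric, has bounded hyperbolic derivatives of all orders, and solves $(\Delta_i-z)U_j=0$.

Each $U_j$ is also invariant under simultaneous horizontal translation of $w$ and $w'$. Indeed, shifting $\theta$ by $\pm2\tau e^{-r-t}$ produces translation by $\tau$ in the limit, and changes $e^{-ij\theta}$ by $o(1)$.

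It is enough to show that all $U_j$ vanish. To see this, let $P$ be the Poisson kernel of the disc, normalized to have mean $1$. Then
$$d(b,\iota_\theta w)=r-\log\operatorname{Im}w-\log P(b,\theta)+o(1),$$
locally in $C^1$. Restricting the inner integral in (6.1) to $B(y,t_0)$ changes the whole expression by $O(e^{-t_0/2})+o(1)$. By the asymptotics of $G_0$, the restricted expression is $o(1)$ plus a bounded multiple of
$$\iint P(b,\theta)^s\chi'(t)\int_{B(i,t_0)}q\big(\nabla u^{\theta,t}(i,\cdot),\nabla(\operatorname{Im}w)^s\big)\,dw\,dt\,d\theta .$$
Here $q$ is centred at $i$, in the vertical direction. Expanding $P(b,\theta)^s$ in a Fourier series shows that this tends to zero if all $U_j=0$.

*Step 2: $U_j$ vanishes on the diagonal.* Let $f_j(\tau)=U_j(ie^{-\tau},ie^{-\tau})$. Fix a point $o'=\varrho e^{i\varphi}$ of the disc. In polar coordinates about $o$, the circle of radius $r+\tau$ about $o'$ is
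$$\rho=r+\tau+\log P(o',\theta)+o(1).$$
Its normalized length measure is $(P(o',\theta)+o(1))\,d\theta/2\pi$. Apply Proposition 10(A) with centre $o'$, take the $j$-th Fourier coefficient in $\varphi$, and pass to the limit. We obtain
$$\int e^{ij\theta}P(\varrho,\theta)\,f_j\big(\tau+\log P(\varrho,\theta)\big)\,d\theta=0\qquad(0\le\varrho<1,\ \tau\in\mathbb R).$$
The Taylor coefficient of $\varrho^{|j|}$ in this expression is
$$\frac{2\pi}{|j|!}(\partial_\tau+1)\cdots(\partial_\tau+|j|)f_j .$$
One checks this on exponentials $e^{\nu\tau}$, by expanding $P^{1+\nu}=(1-\varrho^2)^{1+\nu}|1-\varrho e^{i\theta}|^{-2-2\nu}$. So $f_0=0$, and each other $f_j$ is a combination of $e^{-\tau},\dots,e^{-|j|\tau}$. Since $f_j$ is bounded on $\mathbb R$, it is zero. By translation invariance, $U_j$ vanishes on the diagonal.

*Step 3: $U_j$ vanishes identically.* Write $U_j(\xi+iv,\xi'+iv')=U(\xi-\xi',v,v')$. This function is real analytic by ellipticity. Subtracting its two eigenvalue equations shows that $K=U(0,v,v')$ and $K=\partial_\xi U(0,v,v')$ both satisfy
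$$(\partial_v^2-\partial_{v'}^2)K=z\,(v'^{-2}-v^{-2})K.$$
Both vanish at $v=v'$: the first by Step 2, and the second by symmetry.

Put $v=v_0+\tau$ and $v'=v_0-\tau$, so that the left side becomes $\partial_{v_0}\partial_\tau K$. If $K\not\equiv0$, write
$$K=\tau^na(v_0)+O(\tau^{n+1}),\qquad n\ge1,\quad a\not\equiv0.$$
The equation forces $a'=0$. Boundedness of the hyperbolic derivatives gives $|a(v_0)|\le Cv_0^{-n}$ for $v_0\ge1$. So $a=0$, a contradiction.

Thus $U$ and $\partial_\xi U$ vanish at $\xi=0$. By the eigenvalue equation, so do all higher $\xi$-derivatives. Analyticity gives $U=0$. ∎

*Proof of Proposition 5.* Apply Lemma 8 with $f=u_{x'}$, and let $T(\rho)$ be the circle mean of $f$. By (3.6) and Lemma 4(c), on $\mathcal U_2$,
$$\mathcal D=\int\beta\Big(-\frac2{1+s}\big(T''+\tfrac z2T\big)-T'\Big)2\pi\sinh\rho\,d\rho+\int\beta\,\mathcal K(y,x')\,dy+O\big(r^3e^{-r/4}+\delta e^{r/2}\big).$$
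The error is $o(1)$. Since $T''+T'+zT=O(\delta+e^{-2\rho})$, the expression in large parentheses equals
$$\frac{1-s}{1+s}(T'+sT)+O(\delta+e^{-2\rho}).$$
Green's formula gives
$$2\pi\sinh\rho\,(G_0T'-G_0'T)=u(o,x')+O(\delta e^{\rho/2}),$$
and $G_0'=-sG_0(1+O(e^{-2\rho}))$. Consequently
$$\mathcal D=c_*\,u(o,x')+\int\beta\,\mathcal K(y,x')\,dy+o(1),\qquad c_*=\frac{(1-s)(1-2s)}{1+s}\int e^{(2s-1)t}\chi(t)\,dt .$$
We have $|c_*|\asymp1$, by (5.1) and because $I$ stays away from $1/4$.

Use Lemma 9 with $S=c_*u(o,x')$, $\phi=\phi_1$ and $p=\lceil\ell^2\rceil$. On $\mathcal U_2\setminus\mathcal B$, Proposition 10(B) and (4.1) give
$$\|V\|_2\le C\ell^{-5},\qquad\|V\|_1\le C\ell^{90}.$$
Hence $\Theta\le C\ell^{-4}$ by (3.4). Together with Lemma 11, this shows that $\Xi=o(1)$ on this set.

On $\mathcal U_2\cap\mathcal B$ we still have $\|V\|_2\le C\ell^{1/2}$, $\|V\|_1\le C\ell^{90}$ and $|\mathcal D-S|\le C$. So $\Xi\le C\ell^4$ there. It follows that
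$$\|\phi_1\,u(o,x')\|_{L^{2p}}\le o(1)+C\ell^4e^{-\ell^3/(2p)}=o(1).$$

Finally, suppose that $X\in\mathcal G$ and $\delta/2<\Lambda\le\delta$. Then $\phi_1(X)=1$. By (2.5), $|u|\ge1/4$ on a subset of $X^2$ of normalized measure at least $C^{-1}g^{-2}$. The probability of this event is therefore at most
$$Cg^2\big(4\|\phi_1u\|_{L^{2p}}\big)^{2p}\le e^{-\ell^2}$$
for large $g$. This proves Proposition 5, and with it Theorems 1 and 2 and Corollary 3. ∎
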